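\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cg}{\check{\mathfrak{g}}}
\newcommand{\cG}{\check{G}}
\newcommand{\gc}{\hat{\mathfrak{g}}_{crit}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\tD}{\widetilde{\mathcal{D}}}
\newcommand{\tV}{\widetilde{V}}
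\newcommand{\md}{\text{-}\mathrm{mod}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Op}{\mathrm{Op}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}

\title[Hecke eigenmodules at the critical level]{Hecke eigenmodules for chiral differential operators at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple, simply-laced group of adjoint type, and let $\D$ be its algebra of chiral differential operators at the critical level. For an arbitrary, possibly irregular, $\cG$-local system $\sigma$ on the punctured disc, we determine all modules with Hecke eigenvalue $\sigma$ over $\D$ and over its Drinfeld--Sokolov reductions. For the two-sided reduction they are the multiples of a single irreducible module. For the one-sided reduction, and for $\D$ itself, they form the categories of Kac--Moody modules, respectively bimodules, whose central character is a fixed oper structure on $\sigma$. These are the multiplicity one, localization and Peter--Weyl statements of the local geometric Langlands correspondence at the point $\sigma$.
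\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\g$ be a simple, simply-laced complex Lie algebra of rank $\ell$. Let $G$ be its adjoint group and $\cG$ the Langlands dual group, which is simply connected. Put $K=\C((t))$. A $\cG$-local system on the punctured disc is a connection $\partial_t+\sigma$, with $\sigma\in\cg(K)$, taken up to the gauge action
\[
g\cdot\sigma=g\sigma g^{-1}-(\partial_tg)g^{-1}.
\]
Formulas of this kind are to be read in a faithful representation of $\cG$. Fix a principal $\mathfrak{sl}_2$-triple $p_{-1},2\rho,p_1$ in $\cg$, and a homogeneous basis $p_1,\dots,p_\ell$ of the centralizer of $p_1$, of degrees $d_1,\dots,d_\ell$. By an \emph{oper} we mean a connection in the canonical form $\partial_t+p_{-1}+\sum v_i(t)p_i$. Frenkel and Zhu proved that every $\sigma$ is gauge equivalent to an oper.\footnote{In \cite[\S\S2--3]{FZ} an element of the simply connected group brings $\sigma$ to the form $t^jp_{-1}+\sum v_i(t)p_i$, for any sufficiently negative $j$. If $j$ is even, then $t^{j\rho}$ lies in $\cG(K)$ and removes the factor $t^j$. A unipotent gauge transformation restores the canonical form.}

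We will mostly write chiral algebras as vertex algebras, with translation operator $T$. No grading or finiteness condition is imposed on modules. Let $V$ be the vacuum algebra of the affine Kac--Moody algebra $\gc$ at the critical level, and let $\z$ be its center. By the Feigin--Frenkel theorem \cite{FF,Fr} we have $\z=\C[T^ju_i]$, with $u_i$ of weight $d_i+1$, in such a way that
\[
\bA=p_{-1}+\sum u_ip_i\in\cg\otimes\z
\]
is the universal oper. The coefficients of the field $\bA(z)$ topologically generate the center $Z$ of the completed enveloping algebra, and $Z$ is the algebra of functions on the space $\Op$ of opers on the punctured disc. For $\chi\in\Op(\C)$ we write $\gc\md_\chi$ for the category of smooth modules with central character $\chi$.

\subsection{}
Let $\D$ be the algebra of chiral differential operators on $G$ at the critical level \cite{AG}. Its modules play the role of critically twisted D-modules on $G((t))$. It is generated by $\OO(G[[t]])$ together with either one of two commuting embeddings $l,r:V\to\D$. Let $\tau$ be the diagram automorphism $-w_0$, and put $r'=r\circ\tau$. Then $l=r'$ on $\z$ by \cite[Theorem 5.4]{FG1}, and we use this map to view $\z$ as a subalgebra of $\D$. It is not central there. Writing $\Psi$ for the Drinfeld--Sokolov reduction, and reducing first along $l$, we obtain
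\[
\W=\Psi(\D),\qquad \B=(\Psi\boxtimes\Psi)(\D).
\]
In \cite{Ar} these are called the \emph{equivariant W-algebra} and the \emph{chiral universal centralizer}.

Fortuna \cite{Fo} showed that the neutral block $\B^0\subset\B$ is the chiral envelope of a chiral extension of the algebroid $\Omega^1(\z)$. This algebroid consists of the infinitesimal gauge transformations between opers. A $\B^0$-module is thus a sheaf on $\Op$ with a twisted infinitesimal descent datum to the stack of local systems.

The local geometric Langlands correspondence predicts much more. Frenkel and Gaitsgory \cite{FG2,FG3} postulate a universal category over the stack of local systems, acted on by $G((t))$, whose fiber at $\sigma$ is $\gc\md_\chi$ for any oper structure $\chi$ on $\sigma$. The usual candidate for it is the category of Whittaker D-modules on $G((t))$, and $\Psi$ is the algebraic counterpart of the Whittaker model \cite{Ra}. One therefore expects the fiber of $\W\md$ at $\sigma$ to be $\gc\md_\chi$, and the fiber of $\B\md$ to be the category of vector spaces. The second statement is the analogue of the existence and uniqueness of a Bessel function with a given Langlands parameter. We will prove both.

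\subsection{}{\scshape Hecke eigenmodules.}
The fibers in question have a simple definition, in which no oper structure is chosen.

\begin{defn}
Let $B$ be a vertex algebra with a homomorphism $\z\to B$, and let $\sigma\in\cg(K)$. A \emph{$B$-module with Hecke eigenvalue $\sigma$} is a $B$-module $M$ together with a $\cG$-valued field $g(z)$ such that:
\begin{itemize}
\item the fields $f(g(z))$, for $f\in\OO(\cG)$, commute with each other and with the fields of $\z$, and $f\mapsto f(g(z))$ is a homomorphism of algebras;
\item these fields are local with respect to all the fields of $B$;
\item $g(z)\cdot\sigma(z)=\bA(z)$, that is, $\partial_zg(z)=g(z)\sigma(z)-\bA(z)g(z)$.
\end{itemize}
We denote the resulting category by $B\md_\sigma$.
\end{defn}

The name comes from the theorem of Beilinson and Drinfeld \cite{BD1} that a Hecke functor acts on the vacuum module as tensor product with the corresponding vector bundle of the universal oper. The field $g(z)$ identifies the effect of the Hecke functors, at a point $z$ moving in the punctured disc, with the local system $\sigma$. This is a critical level form of Beilinson's proposal \cite{Be} to define Langlands parameters by twisting a chiral Hecke algebra. These interpretations are not used in the proofs.

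\subsection{}{\scshape Main Theorem.}
We let $\gc$ act on $\W$-modules through $r'$, and on $\D$-modules through $l$ and $r'$. Let $G^{sc}$ be the simply connected cover of $G$.

\begin{Theorem}\label{main}
Let $\sigma$ be any $\cG$-local system on the punctured disc, and let $\chi$ be any oper gauge equivalent to it. There are equivalences of categories
\begin{enumerate}
\item $\B\md_\sigma\simeq\Vect$;
\item $\W\md_\sigma\simeq\gc\md_\chi$;
\item $\D\md_\sigma\simeq(\gc\oplus\gc)\md_{\chi,\chi}$.
\end{enumerate}
For each copy of $\gc$, the equivalences $(2)$ and $(3)$ commute up to isomorphism with twisting by elements of $G^{sc}(K)$, and they match the modules integrable for any given connected closed subgroup of $G^{sc}[[t]]$.
\end{Theorem}

Thus $(3)$ also describes the Hecke eigenmodules on $G((t))/J$ for a level subgroup $J$ of any depth. The theorem concerns abelian categories and one local system at a time. We do not prove a derived statement over the whole stack of local systems, and the argument needs $\g$ to be simply-laced.

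\subsection{}
Statements of this kind have so far been available for tori, or under restrictions on the ramification. Beilinson treated tori in \cite{Be}. For a regular oper $\chi$, the identification of $\gc\md_\chi$ with Hecke eigensheaves on the affine Grassmannian was conjectured in \cite{FG2}, proved for Iwahori-monodromic objects in \cite{FG4}, and proved in full by Raskin and Yang \cite{RY}. It has the same shape as the case $J=G[[t]]$ of $(3)$. Spherical and Iwahori-equivariant modules are described spectrally in \cite{FG3} and \cite{Na}, and modules over the equivariant W-algebra are studied, mainly at generic level, in \cite{Si}. Factorization is used to reach the punctured disc in \cite{Bo} and \cite{CFGY}. We know of no earlier form of $(1)$, $(2)$ or $(3)$ for a non-abelian group and an arbitrary irregular $\sigma$.

\subsection{}{\scshape Structure of the proof.}
In Section \ref{reform} we tensor with a lattice vertex algebra and split off two Kac--Moody factors. This reduces Theorem \ref{main} to a statement about the remaining factor $C$. The isomorphism responsible for the splitting is constructed in Section \ref{theta}. It rests on the fact that a deformation of $\z$, which in \cite{Fo} comes from $\Psi$, can also be realized as a subalgebra, namely as a level one coset. This is the critical limit of the construction of \cite{ACL}. The idea that such limits carry a hidden action of $\cG$, and can be twisted by connections, appears in \cite{CG} and \cite{FL}.

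In Section \ref{exist} we construct one eigenmodule from the dualizing complex of the Beilinson--Drinfeld Grassmannian of $\cG$. For related uses of this complex as a factorization algebra see \cite[3.10]{BD2} and \cite{CFGY}. In Section \ref{conv} we prove uniqueness, by showing that the convolution of two eigenmodules is, as a $C$-module, a multiple of either factor. The symmetry between left and right is used here in the spirit of Gelfand and Kazhdan \cite{GK}.

\section{Reformulation of the Theorem}\label{reform}

\subsection{}
A gauge transformation of $\sigma$ is absorbed by multiplying $g(z)$ on the right. From now on we therefore assume that $\sigma=\chi$.

A \emph{$K$-algebra} will mean a vertex algebra $\A$ with a homomorphism from the differential field $(K,\partial_t)$ to its center. We write $\A\md$ for the category of its modules on which each $f\in K$ acts by the scalar field $f(z)$. These are the chiral algebras on the punctured disc and their modules at the puncture. Let
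\[
\Y=K\otimes\z\otimes\OO(\cG),\qquad Tg=g\sigma-\bA g,
\]
where $g$ is the tautological point of $\cG$. This is a commutative $K$-algebra, and there is a homomorphism $\epsilon:\Y\to K$ with $\epsilon(\bA)=\sigma$ and $\epsilon(g)=1$. Put
\[
\tV=V\otimes_\z\Y,\qquad V_\chi=\tV\otimes_{\Y,\epsilon}K.
\]
Then $V_\chi\md=\gc\md_\chi$. The following observation, proved by descending induction on $n$, will be used several times.

\begin{lem}\label{desc}
Let $T$ and $D_n$, $n\geq0$, be operators with $[D_n,T]=nD_{n-1}$. A $T$-stable subspace which is killed by $D_n$ for all large $n$ is killed by every $D_n$.
\end{lem}

\subsection{}
A \emph{$\sigma$-extension} of $B$ is a $K$-algebra with a homomorphism from $B$ and a $K$-linear homomorphism from $\Y$ which agree on $\z$. In a $\sigma$-extension, an element $v$ that commutes with $\z$ also commutes with $\Y$. To see this, apply Lemma \ref{desc} to $D_n=v_{(n)}$ and to the $K\otimes\z$-span of the entries of $g$.

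We call a vertex algebra with a homomorphism from $V$ \emph{spherical} if the action of $\g[[t]]$ on it integrates to $G[[t]]$. In Section \ref{exist} we prove the following.

\begin{prop}\label{univ}
\begin{enumerate}
\item Each of $B=\D,\W,\B$ has an initial $\sigma$-extension $\widetilde B$. The algebra $\tD$ is spherical for both $l$ and $r'$, and $\widetilde\W=\Psi(\tD)$, $\widetilde\B=\Psi(\widetilde\W)$.
\item The category $\D\md_\sigma$ is non-zero.
\end{enumerate}
\end{prop}

The algebra $\widetilde B$ is generated by $B$ and $\Y$, so it has countable dimension over $K$. Since mutually local fields generate a vertex algebra \cite{Li}, we have $B\md_\sigma=\widetilde B\md$.

\subsection{}\label{lattice}
Let $Q$ be the root lattice and $Q^*$ the weight lattice of $\g$. Let $L$ be the lattice vertex algebra of $Q$, that is, the simple affine algebra of level one. Its modules are the direct sums of the irreducible modules $L_\nu$, $\nu\in Q^*/Q$ \cite{DLM}.

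Choose a positive definite even unimodular lattice containing $Q$ as a primitive sublattice; one may take $E_8$, or $D_{8k}^+$ with $k$ large. Let $F$ be its vertex algebra. Every $F$-module is a direct sum of copies of $F$ \cite{DLM}, so $M\mapsto M\otimes F$ is an equivalence from $\A\md$ to $(\A\otimes F)\md$. We have $F=\bigoplus_\nu L_\nu\otimes F_\nu$, where the $F_\nu$ are pairwise non-isomorphic irreducible modules over the lattice algebra $F_0$ of $Q^\perp$. The commutant of $F_0$ in $F$ is $L$.

The next proposition is proved in Section \ref{theta}.

\begin{prop}\label{iso}
For every $L$-module $E$ there is a $\Y$-linear isomorphism
\[
\Theta_E:\tV\otimes E\longrightarrow(V_\chi\otimes_K\Y)\otimes E,
\]
natural in $E$, which becomes the identity after base change along $\epsilon$. If $E$ is a vertex algebra with a homomorphism $L\to E$, then $\Theta_E$ is an isomorphism of $K$-algebras. It fixes $\Y$, the commutant of $L$ in $E$, and the diagonal currents $x\otimes1+1\otimes x$, $x\in\g$.
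\end{prop}

\subsection{}
Let $\A$ be a spherical $\sigma$-extension of $V$, so that it receives a homomorphism from $\tV$. Define $C(\A)$ to be the commutant of $\Theta_F^{-1}(V_\chi\otimes F)$ in $\A\otimes F$.

\begin{lem}\label{split}
We have $C(\A)\subset(\A\otimes L)^{G[[t]]}$, and multiplication gives an isomorphism
\begin{equation}\label{splitF}
(V_\chi\otimes F)\otimes_KC(\A)\simeq\A\otimes F.
\end{equation}
There is also an isomorphism of $K$-algebras
\begin{equation}\label{splitL}
L\otimes C(\A)\simeq\Psi(\A)\otimes L,
\end{equation}
compatible with the natural maps from the commutant of $V$ in $\A$.
\end{lem}

\begin{proof}
Put $F'=\Theta_F^{-1}(F)$. As an $F'$-module, $\A\otimes F$ is a sum of vacuum modules. Hence $\A\otimes F=F'\otimes\A'$, where $\A'$ is the commutant of $F'$. Since $F_0\subset F'$, we have $\A'\subset\A\otimes L$.

The algebra $\A'$ receives $\Theta_F^{-1}(V_\chi)$. The resulting action of $\g[[t]]$ on $\A'$ is the diagonal one, so it is integrable. Moreover $\z$ maps to the central subalgebra $K$, so the modes $s_{(n)}$, with $s\in\z$ and $n\geq0$, act by zero. By \cite[Theorem 6.3]{FG1}, every $\gc$-module $M$ with these two properties satisfies $M=V\otimes_\z M^{\g[[t]]}$. This gives $\A'=V_\chi\otimes_KC(\A)$, and hence (\ref{splitF}).

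Taking commutants of $F_0$ we get $(V_\chi\otimes L)\otimes_KC(\A)\simeq\A\otimes L$. We apply $\Psi$ with respect to the diagonal currents. By \cite[Theorem 1]{ACF}, for any vertex algebra $\A''$ with a homomorphism from $V$ there is an isomorphism of vertex algebras $\Psi(\A''\otimes L)\simeq\Psi(\A'')\otimes L$. It is built from zero modes of elements of the BRST complex of $V\otimes L$, so it fixes the commutant of $V$ in $\A''$. Finally, $\Psi$ is exact on $G[[t]]$-integrable modules (see \cite[\S3]{ACF}) and $\Psi(V)=\z$. Therefore $\Psi(V_\chi)=K$, and (\ref{splitL}) follows.
\end{proof}

\subsection{}
Apply the lemma to $\tD$ and $l$, and call the commutant $C^l$. It contains $r'(V)$ and $\Y$, so the lemma applies to it again. Putting $C=C(C^l)$, we get
\begin{equation}\label{double}
\tD\otimes F\otimes F\simeq(V_\chi\otimes F)\otimes_K(V_\chi\otimes F)\otimes_KC.
\end{equation}
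Here $C$ is the commutant of the first two factors. It does not depend on the order in which $l$ and $r'$ are used.

\begin{Theorem}\label{main2}
The $K$-algebra $C$ has an irreducible module $N$ with $\End_C(N)=\C$, and every $C$-module is a direct sum of copies of $N$.
\end{Theorem}

\begin{proof}[Proof of (Theorem \ref{main2} $\Rightarrow$ Theorem \ref{main})]
By Theorem \ref{main2} and (\ref{double}), there is an equivalence $\Phi$ from $\tD\md$ to $(V_\chi\otimes_KV_\chi)\md$, determined by
\[
\G\otimes F\otimes F\simeq\Phi(\G)\otimes F\otimes F\otimes N.
\]
This is $(3)$.

By (\ref{splitL}) we have $\widetilde\W\otimes L\simeq L\otimes C^l$, compatibly with $r'$. Applying $\Psi$ along $r'$, and using (\ref{splitL}) for $C^l$, we find $\widetilde\B\otimes L\otimes L\simeq L\otimes L\otimes C$. Tensoring an algebra with $L$ replaces its category of modules by a product of $e=|Q^*/Q|$ copies of it. So the product of $e^2$ copies of $\widetilde\B\md$ is $\Vect^{e^2}$, which gives $(1)$. In the same way, $L\otimes C(\widetilde\W)\simeq\widetilde\B\otimes L$ gives $C(\widetilde\W)\md\simeq\Vect$. Now (\ref{splitF}) for $\widetilde\W$ gives $(2)$.

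The isomorphisms defining these equivalences respect the diagonal currents. A module $M$ is integrable for a connected subgroup of $G^{sc}[[t]]$ if and only if $M\otimes F$ is, because $F$ is integrable and contains an invariant vector. This proves the assertion on integrability. An element $h\in G^{sc}(K)$ acts on our algebras by automorphisms, through its Taylor series $h(t+w)\in G^{sc}(K[[w]])$. These automorphisms commute with (\ref{splitF}) and are trivial on $C(\A)$, and the twist of the module $F$ by $h$ is isomorphic to $F$. This proves the assertion on twisting.
\end{proof}

\section{Construction of the isomorphism $\Theta$}\label{theta}

\subsection{}\label{coset}{\scshape A deformation of the center.}
Let $V_\hbar$ be the vacuum algebra over $\C[[\hbar]]$ of level $-h^\vee+\hbar$. Let $S$ be the Sugawara operator $L_0$ of the diagonal action on $V_\hbar\otimes L_\nu$. This module is induced from the $\g[[t]]$-module $L_\nu$, so it has a filtration by Weyl modules. The Weyl module of highest weight $\mu\in\nu+Q$ occurs with graded multiplicity equal to that of the finite-dimensional module of highest weight $\mu$ in $L_\nu$. By the Weyl character and denominator formulas, this is
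\[
m_\mu(q)=\frac{\sum_w(-1)^wq^{|\mu+\rho-w\rho|^2/2}}{\prod_{j\geq1}(1-q^j)^\ell}
=q^{|\mu|^2/2}\,\frac{\prod_{\alpha>0}(1-q^{(\mu+\rho,\alpha)})}{\prod_{j\geq1}(1-q^j)^\ell}.
\]
In particular $m_0=\prod_i\prod_{j>d_i}(1-q^j)^{-1}$ is the character of $\z$, and $m_\mu/m_0$ is a power of $q$ times a polynomial. On the Weyl module of highest weight $\mu$, the eigenvalues of $S$ have finite multiplicities and lie in
\[
\frac{(\mu,\mu+2\rho)}{2(1+\hbar)}+\mathbb{Z}_{\geq0}.
\]

\begin{lem}
The subalgebra $\mathcal{W}_\hbar=(V_\hbar\otimes L)^{\g[[t]]}$ is a $\C[[\hbar]]$-direct summand of $V_\hbar\otimes L$, and its reduction modulo $\hbar$ is $\z\otimes1$.
\end{lem}

\begin{proof}
The non-zero eigenvalues of $S$ are units. Hence its generalized kernel is a direct summand, of graded rank $m_0$, on which $\g$ acts trivially. It is killed by $t\g[[t]]$, because $S+j$ is invertible for every integer $j>0$. Conversely, $S$ kills the invariants. So the generalized kernel is $\mathcal{W}_\hbar$. Its reduction is the generalized kernel of $S$ on $V\otimes L$, which contains $\z\otimes1$ and has the same character.
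\end{proof}

\subsection{}
Let $E$ be an $L$-module. For $s\in\z$ choose a lift $\tilde s\in\mathcal{W}_\hbar$, and for $n\geq0$ define an operator on $V\otimes E$ by
\[
s_{\{n\}}=\hbar^{-1}\tilde s_{(n)}\pmod\hbar.
\]
It does not depend on the lift, since two lifts differ by an element of $\hbar\mathcal{W}_\hbar$ and $\z$ is central. It commutes with the diagonal currents, and it kills any given vector when $n$ is large. The vertex algebra identities give
\begin{gather}
[s_{\{n\}},Y(v,z)]=\sum_j\tbinom njz^{n-j}Y(s_{\{j\}}v,z),\qquad[s_{\{n\}},T]=ns_{\{n-1\}},\label{id1}\\
[s_{\{n\}},s'_{\{n'\}}]=\sum_j\tbinom nj(s_{\{j\}}s')_{\{n+n'-j\}},\qquad(Ts)_{\{n\}}=-ns_{\{n-1\}},\label{id2}\\
(ss')_{\{n\}}=\sum_{j\geq0}\big(s_{(-j-1)}s'_{\{n+j\}}+s'_{(-j-1)}s_{\{n+j\}}\big).\label{id3}
\end{gather}
In (\ref{id1}) one may take $v\in V\otimes L$ in general, and $v\in V\otimes E$ if $E$ is an algebra.

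On $\z$ itself the operators $s_{\{n\}}$ form the Poisson structure obtained by varying the level. Up to a non-zero factor, this is the Drinfeld--Sokolov structure on opers \cite{FF,Fr}. We need the known identification of its algebroid with the Atiyah algebroid of the universal $\cG$-bundle; see \cite[\S\S3.5--3.7]{BD1} and \cite[\S4]{FG2}. Put $\mathcal{P}=\z\otimes\OO(\cG)$, with $Tg=-\bA g$. The statement is as follows.

\smallskip
\emph{The $s_{\{n\}}$ extend to derivations of $\mathcal{P}$ which commute with right translations, kill any given element for large $n$, and satisfy $(\ref{id1})$--$(\ref{id3})$. Every derivation of $\mathcal{P}$ is uniquely a possibly infinite sum $\sum c_{i,n}(u_i)_{\{n\}}$ with $c_{i,n}\in\mathcal{P}$.}
\smallskip

Concretely, a point of $\Spec\mathcal{P}$ is an oper $\nabla$ on the disc with a fundamental solution. A tangent vector is a series $x(w)\in\cg[[w]]$ such that $\nabla x$ takes values in the span of the $p_i$. Such an $x$ is freely determined by the $\ell$ series $(x(w),p_j)$, and $(u_i)_{\{n\}}$ corresponds, up to a factor, to $(x(w),p_j)=\delta_{ij}w^n$.

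We extend the $s_{\{n\}}$ to $\Y=K\otimes\mathcal{P}$ by $K$-linearity. The identities (\ref{id1}) persist, because $\sigma$ enters $T$ through right translations. The joint kernel of these operators on $\Y$ is $K$. Lemma \ref{desc}, applied to $1\otimes s_{\{n\}}$, now gives the following.

\begin{lem}\label{finite}
Let $U$ be a $K$-vector space with a connection $T$. Every finite-dimensional $T$-stable $K$-subspace of $U\otimes_K\Y$ is contained in $U\otimes1$.
\end{lem}

\subsection{}{\scshape Proof of Proposition \ref{iso}.}
\begin{proof}
Put $U=V\otimes E$. The operators $s_{\{n\}}$ act on $U\otimes_\z\mathcal{P}$ by the Leibniz rule. Using the frame $(u_i)_{\{n\}}$, we obtain a connection on this module over $\Spec\mathcal{P}$. It is flat, because (\ref{id2}) and (\ref{id3}) expand the commutators of the frame by the same formulas on $\mathcal{P}$ and on $U\otimes_\z\mathcal{P}$. We claim that it is trivial. It is enough to treat $E=L_\nu$.

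The derivations of $\mathcal{P}$ that commute with right translations have coefficients $c_{i,n}$ in $\z$, so they act on $U$. Among them are the partial derivatives $\partial/\partial(T^ju_i)$, and a copy of $\cg$ which commutes with these and with $\z$. By homogeneity, $\partial/\partial(T^ju_i)$ lowers the weight on $U$ by $d_i+1+j$. The weights of $U$ are bounded below, so Taylor's formula gives $U=\z\otimes U_0$, where $U_0$ is the joint kernel of the partial derivatives.

All these operators, and $\z$, commute with $S$. By \ref{coset}, the character of a generalized eigenspace of $S$ in $U$ is $m_0$ times a finite sum of powers of $q$. Hence the generalized eigenspaces of $S$ in $U_0$ are finite-dimensional, and the action of $\cg$ on $U_0$ integrates to the simply connected group $\cG$. The horizontal sections of $U\otimes_\z\mathcal{P}=U_0\otimes\mathcal{P}$ are $(U_0\otimes\OO(\cG))^{\cg}$, and they generate it freely. This proves the claim.

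Let $U^\nabla\subset\tV\otimes E$ be the joint kernel of the $s_{\{n\}}$. We have shown that $U^\nabla\otimes_K\Y\to\tV\otimes E$ is bijective. Base change along $\epsilon$ identifies $U^\nabla$ with $V_\chi\otimes E$, and these two isomorphisms define $\Theta_E$. If $E$ is an algebra, then $U^\nabla$ is a subalgebra by (\ref{id1}), and both isomorphisms are homomorphisms. The diagonal currents and the commutant of $L$ in $E$ commute with $\mathcal{W}_\hbar$. So they lie in $U^\nabla$ and are fixed by $\Theta_E$.
\end{proof}

\section{Construction of the algebra $\tD$ and of an eigenmodule}\label{exist}

\subsection{}
We begin with two standard facts on formal connections; compare \cite{BV}.

\begin{lem}\label{ode}
\begin{enumerate}
\item There is an $m\geq0$ such that, for every commutative $\C$-algebra $R$, each element of $\sigma+t^m\cg(R[[t]])$ has the form $h\cdot\sigma$ with $h\in\cG(R[[t]])$.
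\item The functor $R\mapsto\{h\in\cG(R((t))):h\cdot\sigma=\sigma\}$ is an affine algebraic group $\Aut(\sigma)$, of dimension at most $\dim\cG$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\nabla=\partial_t+\mathrm{ad}\,\sigma$. A non-zero scalar differential operator has the form $t^e(p(t\partial_t)+O(t))$ with $p$ a non-zero polynomial. It therefore maps $t^j\C[[t]]$ onto $t^{j+e}\C[[t]]$ for large $j$. By the cyclic vector theorem, there is a $c$ such that $\nabla(t^{j-c}\cg[[t]])\supset t^j\cg[[t]]$ for all large $j$.

Suppose $A\equiv\sigma+t^jy$ modulo $t^{j+1}$, with $y\in\cg\otimes R$. Choose $x\in t^{j-c}\cg[[t]]\otimes R$ with $\nabla x=t^jy$. Then $e^x\cdot A$ equals $A-\nabla x$ up to terms whose order is at least $2j$ minus a constant depending only on $\sigma$. So $e^x\cdot A\equiv\sigma$ modulo $t^{j+1}$ if $j$ is large. Iterating proves $(1)$.

In a faithful representation, $h\cdot\sigma=\sigma$ is a linear differential equation for the matrix $h$. Its solutions over $K$ form a finite-dimensional complex vector space $H$. Applying linear functionals $R\to\C$, we see that its solutions over $R((t))$ form $H\otimes R$. Thus $\Aut(\sigma)$ is a closed subscheme of $H$. Its Lie algebra is $\ker\nabla$, which proves $(2)$.
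\end{proof}

We fix such an $m$ for the rest of the paper.

\subsection{}\label{center}
For $n\geq1$ put $\mathfrak{k}_n=t^n\g[[t]]$ and $\VV_n=\Ind_{\mathfrak{k}_n\oplus\C}^{\gc}\C$. The center acts on $\VV_n$ through the polynomial ring $Z_n$ of functions on the opers with $v_i\in t^{-n(d_i+1)}\C[[t]]$, and $\VV_n$ is free over $Z_n$; see \cite{EF} and \cite[\S7]{FG2}. A \emph{discrete} $Z$-module is a union of $Z_n$-modules.

Let $\Op^{unr}\subset\Op$ be the ind-subscheme of opers which, locally on the base, are $\cG((t))$-gauge equivalent to a connection without pole. Every $G[[t]]$-integrable $\gc$-module is supported on $\Op^{unr}$, in the sense that each vector is killed by the ideal of a closed subscheme of it \cite[\S2]{FG3}. That reference uses the adjoint form of $\cG$. Since our $G$ is adjoint, only the components indexed by the root lattice occur, and on these the gauge transformation lifts to the simply connected form.

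\subsection{}
For a scheme $Y$ of finite type over $\C$, let $\R_Y$ be its residual complex \cite[Chapters VI--VII]{Ha}. This is the dualizing complex whose term in degree $-i$ is the sum of the injective hulls of the residue fields at the points of dimension $i$. It is a complex of right D-modules, in the sense of \cite[\S7.10]{BD1} when $Y$ is singular. The trace of a proper map is a map of complexes. For a closed embedding $Y'\subset Y$, it identifies $\R_{Y'}$ with the annihilator of the ideal of $Y'$. For an ind-scheme we take the union over closed subschemes.

The K\"unneth isomorphism is represented by a unique map of complexes $\R_Y\boxtimes\R_{Y'}\to\R_{Y\times Y'}$. Indeed, the target is a bounded complex of injectives, and dimensions of supports rule out non-zero homotopies. By uniqueness, these exterior products are associative, symmetric, and compatible with traces.

\subsection{}{\scshape The complexes $\E_I$.}
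Let $X$ be the affine line, with coordinate $w$. For a finite set $I$, let $\widehat\OO_I$ be the completion of $\OO(X^I)[w]$ along $\prod_{i\in I}(w-z_i)$, and let $\widehat{\mathcal{K}}_I$ be obtained by inverting this product. Points of $\cG$ with values in these rings form the arc and loop groups $\mathcal{J}_I\subset\mathcal{L}_I$ over $X^I$. The quotient $\pi:\mathcal{L}_I\to\Gr_I$ is the Beilinson--Drinfeld Grassmannian, which is ind-projective over $X^I$. All three factorize and have flat connections along $X^I$.

Let $B_I$ be the left D-module on $X^I$ given by the factorization algebra of $\D$ \cite[3.4]{BD2}. The field $\bA(w)$ makes $B_I$ a discrete module over the functions on opers with coefficients in $\widehat{\mathcal{K}}_I$. Let $g(w)$ be the universal loop, and put
\[
A(w)=g(w)^{-1}\cdot\bA(w).
\]
We want to impose the condition that $A$ has no poles. Define
\[
\E_I=\Gamma(\Gr_I,\R_{\Gr_I}\otimes\pi_*\OO_{\mathcal{L}_I})\otimes B_I\otimes{\textstyle\bigwedge^\bullet}\big(\cg\otimes\widehat{\mathcal{K}}_I/\widehat\OO_I\big),
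\]
where the outer tensor products and the exterior powers are over $\OO(X^I)$. The differential is the sum of that of $\R_{\Gr_I}$ and of exterior multiplication by the polar part of $A$. On any given element this polar part is a finite sum, and its coefficients commute. Since $A$ is horizontal, $\E_I$ is a complex of right D-modules on $X^I$.

Let $\E'_I\subset\E_I$ be the subcomplex of $\mathcal{J}_I$-invariants, where $\mathcal{J}_I$ acts by right translations on $\mathcal{L}_I$ and by the adjoint action on the last factor. Projection to $\bigwedge^0$ followed by the trace gives a map of complexes
\begin{equation}\label{trace}
\E'_I\longrightarrow\R_{X^I}\otimes B_I.
\end{equation}

Now let $M$ be a $\D$-module, viewed as a chiral module supported at $0\in X$. We define $\E_I(M)$ in the same way, with three changes. We add the point $0$ to the points $z_i$. We replace $B_I$ by the factorization module of $M$ \cite[3.4.18--3.4.19]{BD2}. Finally, we replace the polar part of $A$ by the class of $A-\sigma$ in $\cg\otimes\widehat{\mathcal{K}}/w^m\widehat\OO$, where $\sigma$ is truncated modulo $w^m$ to a Laurent polynomial. Away from $w=0$ the last change has no effect. For $I=\emptyset$ we get
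\[
\E(M)=\Gamma(\Gr,\R_\Gr\otimes\pi_*\OO)\otimes M\otimes{\textstyle\bigwedge^\bullet}\big(\cg((w))/w^m\cg[[w]]\big).
\]
This formula makes sense for every discrete $Z$-module $M$. It is exact in $M$ and commutes with colimits.

\begin{lem}\label{chiral}
The restrictions to $\Spec K$ of $H^{-1}(\E_{\{1\}})$ and $H^{-1}(\E'_{\{1\}})$ are $K$-algebras $\HH$ and $\HH'$, and there are homomorphisms
\[
K\otimes\D\longleftarrow\HH'\longrightarrow\HH
\]
compatible with maps from $\z$. For a $\D$-module $M$, each $H^i(\E(M))$ is an $\HH$-module.

The algebra $\HH$ contains a $\cG$-valued element $g$. The fields of $g$ and $\bA$ act on $\HH$ and on $H^i(\E(M))$ by the series $g(w)$ and $\bA(w)$ above. The element $A=g^{-1}\cdot\bA$ is central in $\HH$, and $A(z)\equiv\sigma(z)$ modulo $z^m$ on $H^i(\E(M))$.
\end{lem}

\begin{proof}
Let $\Delta$ be the diagonal of $X^2$ and $j$ the inclusion of its complement. By the description of residual complexes and Kashiwara's lemma, there is an exact sequence of complexes
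\[
0\to\Delta_*\E_{\{1\}}\to\E_{\{1,2\}}\to j_*j^*\E_{\{1,2\}}\to0.
\]
Factorization and the exterior product give a map from $j_*j^*(\E_{\{1\}}\boxtimes\E_{\{1\}})$ to the last term. Composing with the connecting homomorphism, we get an antisymmetric chiral operation on $H^{-1}(\E_{\{1\}})$.

Filter $\E_{\{1,2,3\}}$ by supports along the diagonal stratification of $X^3$. On exterior products of three classes, the identity $d_1^2=0$ in the resulting spectral sequence is the Jacobi identity. The same arguments, with the divisors $z_i=0$ added to the stratification, give the action on $H^i(\E(M))$.

They also apply to $\E'_I$ and to $\R_{X^I}\otimes B_I$. In the last case they are the usual passage from a factorization algebra to a chiral algebra, and return $\D$. The inclusion $\E'_I\subset\E_I$ and the map (\ref{trace}) respect exterior products and diagonals, so they induce homomorphisms.

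Let $\phi$ be an element of $\OO(\cG[[w]])\otimes\z$. Then $\phi\,dz$, placed on the unit section of $\Gr_{\{1\}}$, is a cocycle, because $A$ has no pole there. We compute its field. The embedding $X\times\Gr_{\{2\}}\subset\Gr_{\{1,2\}}$, defined by loops that are regular away from $z_2$, and the unit of the factorization algebra give a map of complexes
\[
u:\omega_X[1]\boxtimes\E_{\{2\}}\longrightarrow\E_{\{1,2\}}.
\]
Its derived $!$-restriction to the diagonal is the identity. Off the diagonal, the exterior product of $\phi\,dz_1$ with a cocycle $v$ is $u(dz_1\boxtimes v)$ multiplied by the value of $\phi$ on the jet of $(g(w),\bA(w))$ at $w=z_1$. Expanding this function in powers of $z_1-z_2$ shows that the field of $\phi$ is the tautological one. The same holds on $\E(M)$. For $\phi=1$ this is the unit axiom. For $\phi\in\z$ the cocycle lies in $\E'_{\{1\}}$ and has trace $\phi$.

Finally, contractions in the exterior algebra are null-homotopies for the polar coefficients of $A$ on $\E_{\{1\}}$. So $A_{(n)}=0$ on $\HH$ for $n\geq0$, which means that $A$ is central. On $\E(M)$ the contractions are null-homotopies for the coefficients of $w^j$ in $A-\sigma$, for $j<m$.
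\end{proof}

\subsection{}
The remaining computations take place at a single point. Let $\E^\circ(M)$ be defined like $\E(M)$, with $m$ and $\sigma$ replaced by $0$. Since $\Gr_{\{1\}}=X\times\Gr$, we have
\[
\HH=K\otimes H^0(\E^\circ(\D)),\qquad\HH'=K\otimes H^0\big(\E^\circ(\D)^{\cG[[w]]}\big).
\]

\begin{lem}\label{compute}
\begin{enumerate}
\item The map $\HH'\to K\otimes\D$ is an isomorphism. The space $H^0(\E^\circ(\D))$ is the pull-back of the $Z$-module $\D$ to the $\cG[[w]]$-torsor over $\Op^{unr}$ which classifies the loops $g$ such that $g^{-1}\cdot\bA$ has no pole.
\item For every discrete $Z$-module $M$ we have $H^i(\E(M))=0$ for $i<-\dim\cG$.
\item For the one-dimensional $Z$-module $\C_\chi$, the complex $\E(\C_\chi)$ is not acyclic.
\end{enumerate}
\end{lem}

\begin{proof}
We use the following consequence of Grothendieck duality. Let $Y$ be of finite type, let $P$ be a polynomial ring in finitely many variables, and let $M_0$ be a finitely generated $P$-module. Let $\mathrm{Kos}$ be the Koszul chain complex of a section of a vector bundle on $Y\times\Spec P$. Let $W$ be the zero scheme and $q:W\to\Spec P$ the projection. The homology sheaves of $\mathrm{Kos}$ are $\OO_W$-modules, and the zeroth one is $\OO_W$. There is a spectral sequence from $\mathcal{E}xt^i_W(H_j(\mathrm{Kos}),q^!M_0)$ to the cohomology sheaves of $\mathcal{H}om(\mathrm{Kos},\R_Y\boxtimes M_0)$ in degree $i+j$. If the fibers of $q$ have dimension at most $d$, then $q^!M_0$ lies in degrees $\geq-d$. In that case we conclude:

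\smallskip
\noindent$(*)$ \emph{The complex $\mathcal{H}om(\mathrm{Kos},\R_Y\boxtimes M_0)$ has no cohomology sheaves in degrees below $-d$, and in degree $-d$ its cohomology sheaf is that of $q^!M_0$.}
\smallskip

Our complexes are filtered colimits of complexes obtained by the following truncations. We replace $M$ by a finitely presented $Z_n$-module, and $\Gr$ by a projective subscheme $Y$. In the exterior algebra we bound the order of the pole by a sufficiently large number. We may then write $M=M_0\otimes_PZ_n$, where $P\subset Z_n$ is generated by finitely many coordinates, including all those which enter the differential.

$(1)$ The invariant complex is the complex of sections of $\mathcal{H}om(\mathrm{Kos},\R_Y\boxtimes M_0)\otimes_PZ_n$, whose terms have no higher cohomology. Here $W$ is the locus where $A$ has no pole. A gauge transformation between two connections without pole lies in $\cG[[w]]$, over any $\C$-algebra, because both connections can be gauged to $0$. Hence $q$ is a proper monomorphism, that is, a closed embedding.

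By $(*)$ with $d=0$, the lowest cohomology is $\Hom_P(\OO(W),M)$, in degree $0$, and the trace is its inclusion into $M$. The subschemes of $\Op$ defined by the various $W$ exhaust $\Op^{unr}$. So for $M=\D$ the colimit is all of $\D$, by \ref{center}. Tensoring with the flat algebra $\pi_*\OO$ gives the second assertion.

$(2)$ The section $A-\sigma$ modulo $w^m$ is defined on $\widetilde Y\times\Spec P$, where $\widetilde Y$ is the quotient of $\pi^{-1}(Y)$ by a deep congruence subgroup. Let $e$ be the relative dimension of $\widetilde Y\to Y$. The pull-back of $\R_Y$ is quasi-isomorphic to $\R_{\widetilde Y}[-e]$. The scheme $\pi^{-1}(Y)\times\Spec Z_n$ is affine, and it is faithfully flat over $\widetilde Y\times\Spec P$. So it suffices to examine cohomology sheaves on the latter.

By Lemma \ref{ode}$(1)$, a non-empty geometric fiber of $q$ maps into a subset of $\Gr$ of the form $g_0\Aut(\sigma)\cG[[w]]/\cG[[w]]$. By Lemma \ref{ode}$(2)$, the fiber has dimension at most $e+\dim\cG$. Now apply $(*)$.

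$(3)$ Here $\bA=\sigma$ and we may take $P=\C$. By Lemma \ref{ode}$(1)$, every $R$-point of the zero locus in $\cG((w))$ lies in $\Aut(\sigma)(R)\,\cG(R[[w]])$. The zero locus is therefore contained, as a functor, in $\pi^{-1}(Y)$ for all large $Y$. It contains $1$. Let $W$ be its image in $\widetilde Y$ and let $d=\dim W$. By $(*)$, the lowest cohomology sheaf is $H^{-d}(\R_W)$, placed in degree $e-d$, and it is non-zero. The degree, and the pull-back of this sheaf to the zero locus, do not depend on the truncation, and the transition maps induce the identity on it. Hence it survives in the colimit.
\end{proof}

\subsection{}{\scshape Proof of Proposition \ref{univ}.}
\begin{proof}
$(1)$ For a closed subscheme $\Sigma\subset\Op^{unr}$, the loops $g(w)$ which carry the Taylor series $\sigma(t+w)$ to the given oper form a $\cG$-torsor $\Sigma_\sigma$ over $\Sigma\times\Spec K$. For a $Z$-module $M$ supported on $\Op^{unr}$, let $\Ind(M)$ be the union of the modules $M_\Sigma\otimes_{\OO(\Sigma)}\OO(\Sigma_\sigma)$, where $M_\Sigma$ is the part killed by the ideal of $\Sigma$. The modes of $\Y$ act on $\Ind(M)$. In any $\sigma$-extension $\A$ of $B$, the modes of $\Y$ act on the image of $B_\Sigma$ through $\OO(\Sigma_\sigma)$. So $B\to\A$ extends uniquely to a map $\varphi:\Ind(B)\to\A$ commuting with these modes.

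Suppose that a $\sigma$-extension $\widetilde B$ is identified with $\Ind(B)$ by this map. We claim that it is initial. For $b\in B$ and $y\in\Y$ there is a $k$ such that
\[
(z-w)^kY(b,z)Y(y,w)=(z-w)^kY(y,w)Y(b,z)
\]
on both $\widetilde B$ and $\A$. Multiplication by $z-w$ is injective on $\A((z))((w))$. Hence the set of $v$ satisfying $\varphi(Y(b,z)v)=Y(b,z)\varphi(v)$ for all $b$ is stable under the modes of $\Y$. It contains $B$, so it is all of $\widetilde B$. Thus $\varphi$ commutes with a generating set of fields, and is a homomorphism.

By Lemmas \ref{chiral} and \ref{compute}$(1)$, there is a homomorphism $\D\to\HH$. Let $\tD$ be the quotient of $\HH$ by the central relation $A=\sigma$. It is a $\sigma$-extension, and it equals $\Ind(\D)$ by Lemma \ref{compute}$(1)$. So it is initial. The currents commute with $\Y$, so they act on $\Ind(\D)$ through $\D$. In particular $\tD$ is spherical. Since $\Sigma_\sigma$ is flat over $\Sigma$, the functor $\Ind$ commutes with $\Psi$. Therefore $\Psi(\tD)=\Ind(\W)$ and $(\Psi\boxtimes\Psi)(\tD)=\Ind(\B)$, and these are initial as well.

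$(2)$ Choose $n$ with $\chi\in\Spec Z_n$, and let $G_n\subset G[[t]]$ be the congruence subgroup with Lie algebra $\mathfrak{k}_n$. Consider the $\D$-module of delta-functions along $G_n$ \cite{AG},
\[
\delta_n=\Ind_{\mathfrak{k}_n\oplus\C}^{\gc}\OO(G_n).
\]
We claim that $\E(\delta_n)$ is not acyclic. Suppose that it is.

The continuous Chevalley complex for the right action of $\mathfrak{k}_n$ on $\OO(G_n)$ resolves $\C$. After induction, it gives a right resolution of the $Z$-module $\VV_n$ by direct sums of copies of $\delta_n$. Shifting dimensions, for every $k$ we get $H^i(\E(\VV_n))=H^{i-k}(\E(M_k))$ for some discrete $Z$-module $M_k$. By Lemma \ref{compute}$(2)$, $\E(\VV_n)$ is acyclic. Since $\VV_n$ is free, $\E(Z_n)$ is acyclic too. But $\C_\chi$ is a filtered colimit of quotients of $Z_n$ by finite regular sequences. So $\E(\C_\chi)$ is acyclic, contradicting Lemma \ref{compute}$(3)$.

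Take an irreducible subquotient $M$ of a non-zero $\HH$-module $H^i(\E(\delta_n))$. It has countable dimension, so by Schur's lemma the central field $A(z)$ acts by a scalar series. This series is congruent to $\sigma$ modulo $z^m$, and hence equals $h\cdot\sigma$ for some $h\in\cG(\C[[z]])$. The field $g(z)h(z)$ makes $M$ an object of $\D\md_\sigma$.
\end{proof}

\section{Convolution of eigenmodules}\label{conv}

\subsection{}\label{star}
Let $\G$ be a $\tD$-module and $M$ a smooth $\gc$-module. The currents $r(x)\otimes1+1\otimes x$ on $\G\otimes M$ have twice the critical level, so the BRST complex $\G\otimes M\otimes\bigwedge^{\infty/2}$ is defined. We write $\G\star M$ for the sum of its cohomology groups. For vertex algebras, $H^0$ will denote the degree zero cohomology of the same complex.

Our conventions are that $l$ and $r$ act on $\OO(G[[t]])$ by $(l(h)f)(\gamma)=f(h^{-1}\gamma)$ and $(r(h)f)(\gamma)=f(\gamma h)$. For a spherical algebra $\A$, the coaction
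\[
\varrho:\A\to\OO(G[[t]])\otimes\A,\qquad\varrho(b)(\gamma)=\gamma^{-1}b,
\]
is a homomorphism of vertex algebras. Its image consists of invariants, and hence of cocycles in $\D\otimes\A$. By \cite[Theorem 5.5]{AG}, it induces an isomorphism of $\gc$-modules $V\to H^0(\D\otimes V)$, where $\gc$ acts on the target through $l$. Consequently
\begin{equation}\label{AG}
\varrho(v)=l(v)\otimes1\quad\text{in }H^0(\D\otimes V),\qquad v\in V.
\end{equation}
In particular $s\otimes1=1\otimes s$ in cohomology for $s\in\z$.

Put $g_1=g\otimes1$, $g_2=1\otimes g$ and $a=g_1^{-1}g_2$. By the last remark, in $H^0(\tD\otimes_K\tV)$ we have
\begin{equation}\label{aeq}
Ta=a\sigma-\sigma a.
\end{equation}
So the entries of $a$ span a finite-dimensional $T$-stable $K$-subspace. By Lemma \ref{desc} they are central, in this algebra and in every $K$-algebra to which it maps. If $M$ is a $\tV$-module, then by (\ref{aeq}) the field $a(z)$ makes $\G\star M$ a module over $\OO(\Aut(\sigma))$. We denote its fiber at the identity by
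\[
\G\circledast M=(\G\star M)\otimes_{\OO(\Aut(\sigma))}\C.
\]

\subsection{}
Suppose that $\G'$ is a second $\tD$-module, regarded as a $\tV$-module through $l$. There are two homomorphisms
\[
\varrho_1,\varrho_2:\tD\to H^0(\tD\otimes_K\tD).
\]
The first is the coaction $\varrho_1(b)(\gamma')=r(\gamma')b$, with values in $\tD\otimes\OO(G[[t]])$. The second is $\varrho$, formed with respect to $l$. Both send a function $f$ on $G[[t]]$ to $f(\gamma\gamma')$, and they agree on $l(V)$ by (\ref{AG}). So they agree on $\D$. Moreover $\varrho_1(g)=g_1$ and $\varrho_2(g)=g_1a$. Therefore \emph{$\varrho_1$ and $\varrho_2$ define the same $\tD$-module structure on $\G\circledast\G'$}.

\subsection{}
Let $M'$ be a $\tV$-module. By \ref{lattice}, there is a $(V_\chi\otimes_K\Y)$-module $M$ with an isomorphism
\begin{equation}\label{MM}
M'\otimes F\simeq M\otimes F
\end{equation}
compatible with $\Theta_F$. If $M'$ is a $\tD$-module, then $M$ is a module over $V_\chi\otimes_KC^l$. In forming $\G\circledast M$ we will only use the action of $V_\chi$ on $M$, pulled back along $\tV\to V_\chi$.

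\begin{prop}\label{key}
There is an isomorphism
\[
(\G\circledast M')\otimes F\simeq(\G\circledast M)\otimes F.
\]
If $M'$ is a $\tD$-module, this isomorphism is $C^l$-linear, where $C^l\subset\tD\otimes F$ acts on the right hand side through $M$ alone.
\end{prop}

\begin{prop}\label{nondeg}
If $\G\neq0$, there is a $V_\chi$-module $M$ with $\G\circledast M\neq0$.
\end{prop}

These will be proved in \ref{pfkey} and \ref{pfnondeg}. We first use them to finish the argument.

\subsection{}{\scshape End of the proof of Theorem \ref{main2}.}
\begin{proof}
By Proposition \ref{univ}$(2)$ and (\ref{double}), both $C$ and $V_\chi$ have non-zero modules. Fix a non-zero $V_\chi$-module $M_0$ and an irreducible $C$-module $N$. Since $C$ has countable dimension over $K$, the module $N$ has countable dimension over $\C$. Hence $\End_C(N)=\C$.

Let $\G$ be the $\tD$-module which corresponds under (\ref{double}) to $M_0\otimes M_0\otimes N$. By Proposition \ref{nondeg}, we can choose a $V_\chi$-module $M$ with $\G\circledast M\neq0$. Let $N'$ be an arbitrary $C$-module, and let $\G'$ correspond to $M\otimes M_0\otimes N'$. We compute the $C$-module
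\[
H=(\G\circledast\G')\otimes F\otimes F
\]
in two ways.

First we use $\varrho_2$. The $(V_\chi\otimes_KC^l)$-module attached to $\G'$ by (\ref{MM}) is $M\otimes N^l$, where $N^l$ is the $C^l$-module with $N^l\otimes F\simeq M_0\otimes F\otimes N'$. By Proposition \ref{key},
\[
H\simeq(\G\circledast M)\otimes F\otimes M_0\otimes F\otimes N',
\]
with $C$ acting on the last factor. Since $\G\circledast M\neq0$, the module $N'$ is a direct summand of $H$.

Next we use $\varrho_1$. By Lemma \ref{split}, an element $c\in C$ lies in $\tD\otimes F\otimes L$, and it is invariant when $G[[t]]$ acts on $\tD$ through $r'$ and on $L$ in the usual way. So applying $\varrho_1$ to the first factor of $c$ has the same effect as applying to its last factor the homomorphism
\[
L\to\OO(G[[t]])\otimes L,\qquad f\mapsto\big(\gamma'\mapsto\tau(\gamma')^{-1}f\big).
\]
Let $W'$ be the space $\G'\otimes F$, made into an $L$-module by this homomorphism. Then the BRST complex of $\G\otimes\G'$, tensored with $F\otimes F$, is the $C$-module $(\G\otimes F\otimes W')\otimes\bigwedge^{\infty/2}$.

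Every $L$-module is a summand of a direct sum of copies of $F$. Thus $H$ is a subquotient of a direct sum of copies of $\G\otimes F\otimes F$, which is a direct sum of copies of $N$. As $N$ is irreducible, $H$ is a direct sum of copies of $N$, and so is its summand $N'$.
\end{proof}

\subsection{}\label{pfkey}{\scshape Proof of Proposition \ref{key}.}
\begin{proof}
The isomorphism (\ref{MM}) commutes with $F_0$. It is therefore a sum of maps $\theta_\nu\otimes\mathrm{id}_{F_\nu}$, with $\theta_\nu:M'\otimes L_\nu\to M\otimes L_\nu$. These define a natural isomorphism
\[
\theta_W:M'\otimes W\to M\otimes W
\]
for every $L$-module $W$. If $M'$ is a $\tD$-module, then $\theta_W$ carries the action of $C^l\subset\tD\otimes L$ to its action on $M$, since this holds for $W=F$.

We claim that if $W$ is a module over a vertex algebra $E$ with a homomorphism $L\to E$, then $\theta_W$ is compatible with $\Theta_E$. By the fusion rules of $L$ \cite{DL}, the $L_\nu$-isotypic part of $E$ acts on the $L_{\nu'}$-isotypic part of $W$ by a tensor product of two operators. One is the lattice intertwining operator $\mathcal{I}_{\nu,\nu'}$, with values in $L_{\nu+\nu'}$, and the other acts between multiplicity spaces. Both $\theta_W$ and $\Theta_E$ are the identity on multiplicity spaces. So the claim reduces to the identities
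\[
\theta_{\nu+\nu'}\circ(Y\otimes\mathcal{I}_{\nu,\nu'})(v,z)=(Y\otimes\mathcal{I}_{\nu,\nu'})(\Theta_{L_\nu}v,z)\circ\theta_{\nu'},\qquad v\in\tV\otimes L_\nu.
\]
These follow from the case $E=W=F$, in which every $\mathcal{I}_{\nu,\nu'}$ occurs with a non-zero coefficient.

Now take $E=\tD\otimes F$ and $W=\G\otimes F$, but map $L$ to $E$ by the coaction
\[
\varrho':L\to\OO(G[[t]])\otimes L,\qquad\varrho'(f)(\gamma)=\gamma f.
\]
We have $r(h)\varrho'(f)=\varrho'(hf)$. Hence, for $x\in\g$, the element $r(x)-\varrho'(x)$ commutes with $\varrho'(L)$, and so it is fixed by $\Theta_E$. The diagonal current $x+\varrho'(x)$, with $x\in\tV$, is fixed as well. Their sum is the current which defines the BRST differential. Since $\Theta_E$ fixes $K\subset E$, it descends to tensor products over $K$. Thus $\Theta_E$ and $\theta_W$ induce compatible isomorphisms
\begin{gather*}
H^0(\tD\otimes_K\tV)\otimes F\simeq\big(H^0(\tD\otimes_KV_\chi)\otimes F\big)\otimes_K\Y,\\
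(\G\star M')\otimes F\simeq(\G\star M)\otimes F.
\end{gather*}

By (\ref{aeq}) and Lemma \ref{finite}, the first isomorphism takes each entry of $a$ to an element of the form $b\otimes1$. We may compute $b$ by applying $\epsilon$, after which $\Theta_E$ is the identity and $g_2=1$. So $a$ goes to $g_1^{-1}$. This is the element used to define $\G\circledast M$, because $g$ maps to $1$ in $V_\chi$. The second isomorphism therefore descends to the fibers at the identity.

Finally, let $c\in C^l\subset(\tD\otimes L)^{G[[t]]}$. Invariance gives $(\gamma^{-1}\otimes1)c=(1\otimes\gamma)c$, that is, $(\varrho_2\otimes1)(c)=(1\otimes\varrho')(c)$. So $c$ acts on $\G\otimes M'\otimes F$ by its action on $M'\otimes W$. We saw above that $\theta_W$ carries this to its action on $M$.
\end{proof}

\subsection{}\label{pfnondeg}{\scshape Proof of Proposition \ref{nondeg}.}
\begin{proof}
By Proposition \ref{key}, it suffices to find a $\tV$-module $M''$ with $\G\circledast M''\neq0$.

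Choose $n$ with $\G^{r(\mathfrak{k}_n)}\neq0$, and let $\mathcal{F}$ be the BRST complex of $\G\otimes\VV_n$. By the semi-infinite Shapiro lemma \cite[3.8]{BD2}, its cohomology is the continuous cohomology $H^\bullet(\mathfrak{k}_n,\G)$, up to a shift. In particular it is non-zero and bounded below. The action of $Z_n$ on $\VV_n$ makes $\mathcal{F}$ a complex of free $Z_n$-modules. The algebra $\Y$ acts on $\mathcal{F}$ through $\G$, and by (\ref{AG}) the two resulting actions of $Z$ agree on cohomology.

Let $v$ be a non-zero class of lowest degree. Let $R_0$ be the quotient of the commutative algebra generated by the modes of $\Y$ by the annihilator of $v$. The field $g(z)$ defines a point $y\in\cG(R_0((t)))$, and $y\cdot\sigma$ is the oper given by the map $Z_n\to R_0$. Let $k$ bound the order of the pole of $\mathrm{Ad}(y^{-1})$. Let $P\subset Z_n$ be the polynomial ring generated by the coefficients of $t^j$, $j<m+k$, of the universal oper.

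Choose a prime $\mathfrak{p}\subset P$ minimal over $\ker(P\to R_0)$, which is the annihilator of $v$ in $P$. It is an associated prime of the lowest cohomology of $\mathcal{F}$. Hence $R\Hom_{P_\mathfrak{p}}(\kappa(\mathfrak{p}),\mathcal{F}_\mathfrak{p})\neq0$, where $\kappa(\mathfrak{p})$ is the residue field. The Koszul resolution of $\kappa(\mathfrak{p})$ is finite and self-dual, and $\mathcal{F}$ has flat terms. So $\mathcal{F}\otimes_P\kappa(\mathfrak{p})$ is not acyclic.

By minimality, $\mathfrak{p}$ lies under a prime of $R_0$. Let $\Omega$ be the residue field of the latter, and put
\[
R=\Omega\otimes_PZ_n,\qquad M'=\VV_n\otimes_{Z_n}R.
\]
Then $\G\star M'$ is the cohomology of $\mathcal{F}\otimes_P\Omega$, so it is non-zero. The universal oper $\bA_R$ over $R$ is congruent to $y_\Omega\cdot\sigma$ modulo $t^{m+k}$. Hence $y_\Omega^{-1}\cdot\bA_R\equiv\sigma$ modulo $t^m$. By Lemma \ref{ode}$(1)$, we have $\bA_R=y'\cdot\sigma$ for some $y'\in\cG(R((t)))$. Letting $g(z)$ act by $y'(z)$ makes $M'$ a $\tV$-module.

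Finally, let $\alpha$ be the tautological point of $\Aut(\sigma)$. Put $M''=M'\otimes\OO(\Aut(\sigma))$, with $g(z)$ acting by $y'(z)\alpha(z)$. Then
\[
\G\star M''=(\G\star M')\otimes\OO(\Aut(\sigma)),
\]
and the field $a$ of $M''$ is $a'\alpha$, where $a'$ is that of $M'$. The relation $a'\alpha=1$ eliminates $\alpha$. Therefore $\G\circledast M''\simeq\G\star M'\neq0$. This proves the proposition, and with it Theorems \ref{main2} and \ref{main}.
\end{proof}

\begin{thebibliography}{CFGY}

\bibitem[ACF]{ACF} T. Arakawa, T. Creutzig, B. Feigin, \emph{Urod algebras and translation of W-algebras}, Forum Math. Sigma 10 (2022); arXiv:2010.02427.

\bibitem[ACL]{ACL} T. Arakawa, T. Creutzig, A. Linshaw, \emph{W-algebras as coset vertex algebras}, Invent. Math. 218 (2019).

\bibitem[AG]{AG} S. Arkhipov, D. Gaitsgory, \emph{Differential operators on the loop group via chiral algebras}, Int. Math. Res. Not. (2002), no. 4.

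\bibitem[Ar]{Ar} T. Arakawa, \emph{Chiral algebras of class $\mathcal{S}$ and Moore--Tachikawa symplectic varieties}, arXiv:1811.01577.

\bibitem[BD1]{BD1} A. Beilinson, V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[BD2]{BD2} A. Beilinson, V. Drinfeld, \emph{Chiral algebras}, AMS Colloquium Publications 51, 2004.

\bibitem[Be]{Be} A. Beilinson, \emph{Langlands parameters for Heisenberg modules}, arXiv:math/0204020.

\bibitem[Bo]{Bo} E. Bogdanova, \emph{Local systems with restricted variation on the formal punctured disc via factorization}, arXiv:2411.05297.

\bibitem[BV]{BV} D. Babbitt, V. Varadarajan, \emph{Formal reduction theory of meromorphic differential equations: a group theoretic view}, Pacific J. Math. 109 (1983).

\bibitem[CFGY]{CFGY} L. Chen, Y. Fu, D. Gaitsgory, D. Yang, \emph{Representations of loop groups as factorization module categories}, preprint, 2025.

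\bibitem[CG]{CG} T. Creutzig, D. Gaiotto, \emph{Vertex algebras for S-duality}, Comm. Math. Phys. 379 (2020).

\bibitem[DL]{DL} C. Dong, J. Lepowsky, \emph{Generalized vertex algebras and relative vertex operators}, Progr. Math. 112, 1993.

\bibitem[DLM]{DLM} C. Dong, H. Li, G. Mason, \emph{Regularity of rational vertex operator algebras}, Adv. Math. 132 (1997).

\bibitem[EF]{EF} D. Eisenbud, E. Frenkel, appendix to M. Musta\c{t}\u{a}, \emph{Jet schemes of locally complete intersection canonical singularities}, Invent. Math. 145 (2001).

\bibitem[FF]{FF} B. Feigin, E. Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Int. J. Mod. Phys. A 7, Suppl. 1A (1992).

\bibitem[FG1]{FG1} E. Frenkel, D. Gaitsgory, \emph{D-modules on the affine Grassmannian and representations of affine Kac--Moody algebras}, Duke Math. J. 125 (2004).

\bibitem[FG2]{FG2} E. Frenkel, D. Gaitsgory, \emph{Local geometric Langlands correspondence and affine Kac--Moody algebras}, in Progr. Math. 253, 2006; arXiv:math/0508382.

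\bibitem[FG3]{FG3} E. Frenkel, D. Gaitsgory, \emph{Local geometric Langlands correspondence: the spherical case}, Adv. Stud. Pure Math. 54 (2009); arXiv:0711.1132.

\bibitem[FG4]{FG4} E. Frenkel, D. Gaitsgory, \emph{Localization of $\hat\g$-modules on the affine Grassmannian}, Ann. of Math. 170 (2009).

\bibitem[FL]{FL} B. Feigin, S. Lentner, \emph{Vertex algebras with big center and a Kazhdan--Lusztig correspondence}, arXiv:2210.13337.

\bibitem[Fo]{Fo} G. Fortuna, \emph{W-algebras and chiral differential operators at the critical level}, arXiv preprint, 2012.

\bibitem[Fr]{Fr} E. Frenkel, \emph{Langlands correspondence for loop groups}, Cambridge University Press, 2007.

\bibitem[FZ]{FZ} E. Frenkel, X. Zhu, \emph{Any flat bundle on a punctured disc has an oper structure}, Math. Res. Lett. 17 (2010); arXiv:0811.3186.

\bibitem[GK]{GK} I. Gelfand, D. Kazhdan, \emph{Representations of the group $GL(n,K)$ where $K$ is a local field}, in Lie groups and their representations, 1975.

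\bibitem[Ha]{Ha} R. Hartshorne, \emph{Residues and duality}, Lecture Notes in Math. 20, 1966.

\bibitem[Li]{Li} H. Li, \emph{Local systems of vertex operators, vertex superalgebras and modules}, J. Pure Appl. Algebra 109 (1996).

\bibitem[Na]{Na} T. Nam, \emph{Iwahori fundamental local equivalence}, arXiv:2608.04207.

\bibitem[Ra]{Ra} S. Raskin, \emph{W-algebras and Whittaker categories}, arXiv:1611.04937.

\bibitem[RY]{RY} S. Raskin, D. Yang, \emph{Affine Beilinson--Bernstein localization at the critical level}, Ann. of Math. 200 (2024).

\bibitem[Si]{Si} D. Simon, \emph{Representation theory of the principal equivariant $\mathcal{W}$-algebra and Langlands duality}, arXiv:2510.06990.

\end{thebibliography}

\end{document}
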